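\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[all]{xy}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newcommand{\C}[1]{\mathcal{#1}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\Kt}{K^{\triangle}}
\newcommand{\To}{\longrightarrow}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Nil}{Nil}
\DeclareMathOperator{\Kr}{Kr}
\DeclareMathOperator{\Ac}{Ac}
\DeclareMathOperator{\eff}{eff}
\DeclareMathOperator{\fp}{mod}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\cof}{cofib}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Coker}{Coker}
\DeclareMathOperator{\map}{map}

\begin{document}

\title{The theorem of the heart without models}
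\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Triangulated category, $t$-structure, algebraic $K$-theory, theorem of the heart}

\begin{abstract}
We define a $K$-theory spectrum for arbitrary small triangulated categories, functorial for all exact functors, and prove that it agrees with Quillen's $K$-theory of the heart of any bounded $t$-structure. No model is assumed. In particular, any two hearts in a triangulated category have equivalent $K$-theory spectra.
\end{abstract}
\maketitle

\section{Introduction}

The Grothendieck group of an abelian category can be read off from any triangulated category in which it sits as the heart of a bounded $t$-structure. The \emph{theorem of the heart} extends this to higher $K$-theory. It was proved by Neeman for triangulated categories with a Waldhausen model \cite{Ne1,Ne2}, and by Barwick for stable $\infty$-categories \cite{Ba}. Models cannot be taken for granted, however. Muro found a triangulated category which has none \cite{Mu}, and further examples followed \cite{MSS,RV,DM,HL}. When models do exist, exact functors need not lift to them \cite{RVN}, and two models of the same category may have different $K$-theory \cite{S1}.

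Here we prove the theorem of the heart from Verdier's axioms alone, integrally and in all degrees.

The triangulated categories, exact categories and stable $\infty$-categories in the statements below are small and idempotent complete. A triangulated category with a bounded $t$-structure is automatically idempotent complete \cite{LC}, and any other one can be replaced by its completion \cite{BS}.

Let $\C E$ be an exact category or a stable $\infty$-category. In the second case a \emph{conflation} means a cofiber sequence. A \emph{$\delta$-functor} from $\C E$ to a triangulated category $\C T$ is an additive functor $F\colon h\C E\to\C T$ on the homotopy category, together with an exact triangle
$$FE'\To FE\To FE''\To\Sigma FE'$$
for each conflation $E'\to E\to E''$, natural in the conflation. The inclusion of a heart is a $\delta$-functor. So is the identity of $h\C E$ when $\C E$ is stable.

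\begin{thm}\label{one}
There is a functor $\Kt$ from the $(2,1)$-category of triangulated categories and exact functors to connective spectra, with $\pi_0\Kt(\C T)\cong K_0(\C T)$. Every $\delta$-functor $\C E\to\C T$ induces a map
$$\iota\colon K(\C E)\To\Kt(\C T),$$
natural with respect to exact functors in both variables.
\end{thm}

The construction occupies Section \ref{spectrum}. Our main result is the following.

\begin{thm}\label{two}
Let $\C T$ be any triangulated category with a bounded $t$-structure, and let $\C H$ be its heart. Then $\iota\colon K(\C H)\to\Kt(\C T)$ is an equivalence of spectra.
\end{thm}

\begin{cor}\label{three}
\begin{enumerate}
\item The hearts of any two bounded $t$-structures on a triangulated category have canonically equivalent $K$-theory spectra.
\item An exact functor between triangulated categories with bounded $t$-structures, whether $t$-exact or not, induces a map between the $K$-theory spectra of the hearts. These maps respect composition. If the functor lifts to stable $\infty$-categories, the map is the usual one.
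\end{enumerate}
\end{cor}

Only the last sentence needs comment. If $\C C$ is a stable $\infty$-category with a bounded $t$-structure, then Barwick's theorem and Theorem \ref{two} show that the natural map $\iota\colon K(\C C)\to\Kt(h\C C)$ is an equivalence.

The definition of $\Kt$ imitates that of $K_0(\C T)$, which is the split Grothendieck group modulo exact triangles. The triangles are parametrized by Freyd's abelian category $\C A$ of finitely presented $\C T$-modules. We would therefore like to take the cofiber of a map from $K(\C A)$ to the split $K$-theory of $\C T$. A model provides such a map. The triangulation only provides Heller's transformation $\theta$, which is natural up to homotopy but need not be coherent. We resolve $K(\C A)$ by all unipotent perturbations of $\theta$, a contractible supply of choices.

Theorem \ref{two} then rests on two properties of an aisle $\C U=\C T_{\geq0}$. Every finitely presented $\C U$-module has a finite projective resolution, and this makes unipotent perturbations invisible in $K$-theory. Moreover, translation is locally nilpotent on these modules, and this reduces the remaining computation to Quillen's localization theorem. Barwick's theorem is used along the way, but only for auxiliary stable $\infty$-categories.

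The closest earlier results are those surveyed in \cite{Ne2}. Neeman defines functorial spaces $K({}^d\C T)$ and $K({}^v\C T)$ which contain $K(\C H)$ as a retract. He proves the theorem of the heart for a third space $K({}^w\C T)$, whose simplices are required to lift to models and which is not a functor of $\C T$. Without a model, Muro, Tonks and Witte proved the theorem for $K_1$ \cite{MTW}. Efimov's theorem of the heart for homotopy $K$-theory \cite{Ef} concerns stable $\infty$-categories. We do not decide whether Theorem \ref{two} holds for $K({}^d\C T)$ or $K({}^v\C T)$. Notice also that, by Schlichting's example \cite{S1}, no functor of $\C T$ can recover the $K$-theory of every stable $\infty$-category.

Several ingredients are borrowed. The presentation \eqref{aus} of $K(\C E)$ goes back to Auslander and Sherman; we use it in the form found in \cite{S2,Ne3} and, for $\infty$-categories, in \cite{Kl,RSW}. Our perturbations of $\theta$ are akin to Vaknin's virtual triangles \cite{Va}. The map $\chi$ of Section \ref{aisle} is modelled on Neeman's map to the $K$-theory of graded objects.

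\section{Heller's transformation}\label{heller}

Let $\C T$ be a triangulated category with translation functor $\Sigma$. A \emph{$\C T$-module} is an additive functor from $\C T^{op}$ to abelian groups, and we write $H_X=\C T(-,X)$. Recall from \cite{Fr} that the finitely presented modules form an abelian category $\C A$, in which kernels and cokernels are computed objectwise and the $H_X$ are projective. Every homological functor from $\C T$ to an abelian category extends to an exact functor on $\C A$, uniquely up to isomorphism. In particular $\Sigma$ acts on $\C A$, and exact functors of triangulated categories induce exact functors between these abelian categories.

Let $\C D=D^b(\C A)$, regarded as a stable $\infty$-category. We index complexes homologically and denote the shift of $\C D$ by $[1]$, keeping $\Sigma$ for the functor induced by the translation of $\C T$. We put
$$\Phi=\Sigma^{-1}[3]\colon\C D\To\C D.$$
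For a full additive subcategory $\C U\subset\C T$ closed under summands, $\Perf\C U\subset\C D$ is the thick subcategory generated by the $H_X$ with $X\in\C U$. It consists of the bounded complexes over $\C U$.

An exact triangle $\Delta=(X\to Y\to Z\to\Sigma X)$ determines a module and a complex,
$$M(\Delta)=\Coker(H_Y\to H_Z),\qquad P(\Delta)=(H_X\to H_Y\to H_Z),$$
the latter in degrees $2,1,0$. The homology of $P(\Delta)$ is $M=M(\Delta)$ in degree $0$ and vanishes in degree $1$. The third morphism of $\Delta$ identifies the homology in degree $2$ with $\Sigma^{-1}M$. Thus there is a cofiber sequence
\begin{equation}\label{theta}
P(\Delta)\To M\stackrel{\theta_M}\To\Phi M.
\end{equation}
The next proposition is due to Heller \cite[\S16]{He}. We include a proof in the form we need.

\begin{prop}\label{hel}
Every $M\in\C A$ is of the form $M(\Delta)$. The morphism $\theta_M$ in $h\C D$ is independent of $\Delta$, natural in $M$, and preserved by exact functors of triangulated categories. For a short exact sequence $M'\to M\to M''$ in $\C A$, the triple $(\theta_{M'},\theta_M,\theta_{M''})$ is a morphism from the associated triangle in $h\C D$ to its image under $\Phi$.
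\end{prop}

\begin{proof}
Completing a presentation of $M$ to an exact triangle gives $\Delta$. A morphism of modules lifts to presentations, hence to triangles. This proves independence and naturality. Exact functors clearly preserve \eqref{theta}. It remains to treat the connecting morphism $M''\to M'[1]$.

Regard an exact triangle as an acyclic complex $X_\bullet$ of representable modules which is \emph{periodic}, meaning that $X_{n+3}=\Sigma^{-1}X_n$ and $d_{n+3}=\Sigma^{-1}d_n$. The sequence \eqref{theta} is defined for every acyclic periodic complex, with $M=\Coker d_1$. It takes degreewise split short exact sequences of such complexes to cofiber sequences.

Let $X_\bullet$ be an exact triangle for $M''$, and apply this to
$$X_\bullet[-1]\To\operatorname{Cone}(1_{X_\bullet[-1]})\To X_\bullet.$$
The first term is an exact triangle, by the rotation axiom. The second is contractible, so its module $L$ is projective. Hence $\theta$ commutes with the connecting morphism of a short exact sequence $N\to L\to M''$ with $L$ projective. Every extension of $M''$ is a pushout of this one, and naturality finishes the proof.
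\end{proof}

\section{The $K$-theory spectrum}\label{spectrum}

We write $K$ for connective and $\KK$ for nonconnective $K$-theory. An extension-closed subcategory of a stable $\infty$-category is an exact $\infty$-category. Its $K$-theory is given by the $S_\bullet$-construction, the cofibrations being the maps with cofiber in the subcategory. Besides additivity and compatibility with filtered colimits, we use the following results.
\begin{itemize}
\item[(K1)] A Serre subcategory $\C B'\subset\C B$ of an abelian category yields a cofiber sequence $K(\C B')\to K(\C B)\to K(\C B/\C B')$. If $\C B'\subset\C B$ is closed under subobjects, quotients and finite sums, and every object of $\C B$ has a finite filtration with quotients in $\C B'$, then $K(\C B')\simeq K(\C B)$ \cite{Qu}.
\item[(K2)] For an exact category, $K(\C E)\simeq K(D^b\C E)$. A thick subcategory of a stable $\infty$-category and its Verdier quotient yield a cofiber sequence in $K$. \emph{Karoubi sequences}, in which the quotient is idempotent completed, are preserved by tensor products and yield cofiber sequences in $\KK$. On idempotent complete categories, $K$ is the connective cover of $\KK$. See \cite{Wa,TT,BGT}.
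\item[(K3)] If a stable $\infty$-category $\C C$ has a bounded $t$-structure, then $K(\C C^\heartsuit)\simeq K(\C C)$ \cite{Ba} and $\KK_{-1}(\C C)=0$ \cite{AGH}.
\end{itemize}

The proof of Theorem \ref{two} requires a relative form of our construction. Let $\C U\subset\C T$ be a full additive subcategory closed under summands. Let $\C A_{\C U}\subset\C A$ consist of the modules $M(\Delta)$ with $X,Y,Z\in\C U$. We assume that $\C A_{\C U}$ is closed under extensions, as it is for $\C U=\C T$.

Let $\C D_{\C U}\subset\C D$ consist of the complexes whose homology lies in the Serre subcategory generated by the $H_X$ with $X\in\C U$. It has a bounded t-structure, and it contains $\Perf\C U$, $\C A_{\C U}$ and $\Phi\C A_{\C U}$. We put
$$\C S_{\C U}=\C D_{\C U}/\Perf\C U.$$
A morphism $f$ of $\C D_{\C U}$ is invertible in $\C S_{\C U}$ precisely when its fiber lies in $\Perf\C U$. In that case $e(f)\in K_0(\C T)$ denotes the alternating sum of the terms of the fiber. For $M\in\C A_{\C U}$, \eqref{theta} shows that $\theta_M$ is invertible in $\C S_{\C U}$ and that $e(\theta_M)=0$.

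\begin{defn}
Finitely many endomorphisms of an object are \emph{jointly nilpotent} if, for some $r$, all products of $r$ of them vanish. A tuple $f_0,\dots,f_k\colon M\to N$ in $\C D_{\C U}$ is \emph{unipotent} if each $f_a$ is invertible in $\C S_{\C U}$ and the endomorphisms $f_a^{-1}f_b-1$ are jointly nilpotent in $h\C S_{\C U}$.
\end{defn}

Unipotence is preserved by omitting or repeating entries. It suffices to check it for the elements $f_0^{-1}f_b-1$. Indeed, if these generate a nilpotent nonunital ring, that ring contains all the $f_a^{-1}f_b-1$.

\begin{lem}\label{twothree}
Let $(f_a',f_a,f_a'')$, $0\leq a\leq k$, be morphisms between two fixed exact triangles in $h\C D_{\C U}$. If two of the tuples $(f'_a)_a$, $(f_a)_a$, $(f''_a)_a$ are unipotent, so is the third.
\end{lem}

\begin{proof}
All these morphisms are invertible in $\C S_{\C U}$, so the $f_a^{-1}f_b-1$ are part of endomorphisms of the source triangle. Choose $r$ such that all products of length $r$ vanish at two vertices. Let $u$ and $v$ be the morphisms entering and leaving the third vertex, and let $\beta,\gamma$ be two such products at that vertex. Since $\beta u=0$, we can write $\beta=\beta'v$. Since $v\gamma=0$, we get $\beta\gamma=0$. Thus all products of length $2r$ vanish.
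\end{proof}

For a stable $\infty$-category $\C C$, let $\Kr^k\C C$ be the stable $\infty$-category of diagrams $f_0,\dots,f_k\colon M\to N$ in $\C C$. Omission and repetition of arrows make $\Kr^\bullet\C C$ a simplicial object.

\begin{defn}
Let $\C W^k_{\C U}\subset\Kr^k\C D_{\C U}$ be the full subcategory of unipotent tuples with $e(f_0)=\dots=e(f_k)$.

Consider also the stable $\infty$-category of objects $M\in\C D$ equipped with maps $f_0,\dots,f_k\colon M\to\Phi M$. Let $\C V^k_{\C U}$ be its full subcategory defined by the following conditions: $M\in\C A_{\C U}$, the tuple $(\theta_M,f_0,\dots,f_k)$ is unipotent, and $e(f_a)=0$ for all $a$.
\end{defn}

By Lemma \ref{twothree} and the additivity of $e$, the category $\C W^k_{\C U}$ is stable. Using Proposition \ref{hel} as well, we obtain the following property.
\begin{equation}\label{prop23}
\parbox{0.82\textwidth}{In a cofiber sequence of objects $(M,f_0,\dots,f_k)$ with all three underlying objects in $\C A_{\C U}$, if two terms lie in $\C V^k_{\C U}$ then so does the third.}
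\end{equation}
In particular $\C V^k_{\C U}$ is closed under extensions. Both families are simplicial in $k$, and there are simplicial exact functors
$$\C A_{\C U}\longleftarrow\C V^\bullet_{\C U}\To\C W^\bullet_{\C U}\longleftarrow\C D_{\C U}.$$
The first remembers $M$, the second sends $(M,f_\bullet)$ to $f_\bullet\colon M\to\Phi M$, and the third sends $M$ to the tuple of identities of $M$.

\begin{prop}\label{resol}
The map $|K(\C V^\bullet_{\C U})|\to K(\C A_{\C U})$ is an equivalence.
\end{prop}

\begin{proof}
We show that $|(S_n\C V^\bullet_{\C U})^\simeq|\to(S_n\C A_{\C U})^\simeq$ is an equivalence for each $n$. The target is constant in the simplicial direction, so the fibers can be computed before realization.

Fix a flag $M_\ast=(M_1\to\dots\to M_n)$ in $S_n\C A_{\C U}$, and let $\Omega$ be the space of maps of diagrams $M_\ast\to\Phi M_\ast$ in $\C D$. By \eqref{prop23}, the fiber in degree $k$ is the union $Z_k\subset\Omega^{k+1}$ of the components whose restriction to every $M_i$ defines an object of $\C V^k_{\C U}$. The subquotients of the flag impose no further condition.

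The shape of the diagram $M_\ast$ is a free category. Hence the homotopy commutative ladder formed by the $\theta_{M_i}$ lifts to a point $\tilde\theta\in\Omega$. This point lies in $Z_0$, and the extra degeneracy
$$(f_0,\dots,f_k)\longmapsto(\tilde\theta,f_0,\dots,f_k)$$
of $\Omega^{\bullet+1}$ preserves $Z_\bullet$. Therefore $|Z_\bullet|$ is contractible.
\end{proof}

\begin{defn}
We define connective spectra
$$Q(\C U)=\cof\bigl(K(\C D_{\C U})\to|K(\C W^\bullet_{\C U})|\bigr),\qquad
\Kt(\C U)=\cof\bigl(|K(\C V^\bullet_{\C U})|\to Q(\C U)\bigr).$$
The \emph{$K$-theory spectrum} of $\C T$ is the case $\C U=\C T$, in which we omit the subscript $\C U$.
\end{defn}

The category $\C W^0_{\C U}$ consists of the arrows with fiber in $\Perf\C U$. By additivity, the fiber functor induces an equivalence
$$\cof\bigl(K(\C D_{\C U})\to K(\C W^0_{\C U})\bigr)\simeq K(\Perf\C U),$$
whose inverse is induced by $P\mapsto(P\to0)$. The inclusion of $0$-simplices thus gives natural maps
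\begin{gather}
K(\Perf\C U)\To Q(\C U),\label{toQ}\\
\cof\bigl(K(\C V^0)\xrightarrow{\ \fib\ }K(\Perf\C T)\bigr)\To\Kt(\C T).\label{level0}
\end{gather}

\begin{proof}[Proof of Theorem \ref{one}]
The pair $(\C D,\Phi)$ is functorial in $\C T$. The categories $\C V^k$ and $\C W^k$ are full subcategories of diagram categories built from this pair. By Proposition \ref{hel}, the conditions defining them are preserved by exact functors. Hence $\Kt$ is a functor.

The group $\pi_0\Kt(\C T)$ is the quotient of the split Grothendieck group $K_0(\Perf\C T)$ by two kinds of elements: the differences $[\fib f_0]-[\fib f_1]$ for objects of $\C W^1$, and the classes $[\fib f]$ for objects of $\C V^0$. All of these vanish in $K_0(\C T)$, by the conditions on $e$. They include the classes $[P(\Delta)]=[X]-[Y]+[Z]$. So the quotient is $K_0(\C T)$.

We now construct $\iota$. Let $\Perf\C E$ be the category of compact additive presheaves of spectra on $\C E$. It is generated by the connective representable presheaves $yE$, and for an exact category it is the category of bounded complexes. For a conflation $\xi=(E'\to E\to E'')$, let $N(\xi)$ be the total cofiber of $yE'\to yE\to yE''$. This presheaf is discrete, equal to the cokernel of $h\C E(-,E)\to h\C E(-,E'')$.

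The $N(\xi)$ form a category $\eff\C E$ which is closed under kernels, cokernels and extensions of $h\C E$-modules. For exact categories see \cite{S2,Ne3}; in the stable case $\eff\C E$ is Freyd's category. Consequently the thick subcategory $\Ac\C E$ which they generate has a bounded $t$-structure with heart $\eff\C E$. The quotient $\Perf\C E/\Ac\C E$ is $D^b\C E$ in the exact case. It is $\C E$ in the stable case, because an additive presheaf is exact precisely when it is right orthogonal to all shifts of the $N(\xi)$. By (K2) and (K3) there is a natural cofiber sequence
\begin{equation}\label{aus}
K(\eff\C E)\To K(\Perf\C E)\To K(\C E).
\end{equation}

A $\delta$-functor $F$ induces $F_!\colon\Perf\C E\to\Perf\C T$, and $F_!N(\xi)=P(F\xi)$. For $N\in\eff\C E$, the complex $F_!N$ therefore has homology only in degrees $0$ and $2$, and a choice of conflation gives an isomorphism $H_2F_!N\cong\Sigma^{-1}H_0F_!N$. Every morphism in $\eff\C E$ comes from a morphism of conflations. So this isomorphism is independent of the choice and natural in $N$. As it takes place in the ordinary category $\C A$, no further coherence is required.

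The Postnikov invariant of $F_!N$ now defines a functor
$$s\colon\eff\C E\To\C V^0,\qquad N\longmapsto\bigl(H_0F_!N\to\Phi H_0F_!N\bigr),$$
whose values are of the form $(M,\theta_M)$. It is exact, since $H_1F_!N=0$ for all $N$, and $\fib\circ\,s\simeq F_!$. Hence \eqref{aus} and \eqref{level0} yield $\iota\colon K(\C E)\to\Kt(\C T)$. Each step is natural in $\C E$ and in $\C T$.
\end{proof}

\section{Nilpotent endomorphisms}\label{nil}

In this section we give a condition under which \eqref{toQ} is an equivalence. Let $\C C$ be an idempotent complete $\Z$-linear stable $\infty$-category. Let $\Nil^k\C C$ be the $\infty$-category of objects of $\C C$ with $k$ endomorphisms which are jointly nilpotent in $h\C C$. The endomorphisms are not required to commute. By the proof of Lemma \ref{twothree}, this is a stable and idempotent complete category.

Giving an object the zero endomorphisms defines a functor $\C C\to\Nil^k\C C$, which is split by the forgetful functor. We put
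$$N^k(\C C)=\cof\bigl(\KK(\C C)\to\KK(\Nil^k\C C)\bigr).$$
The following facts are standard; we recall the arguments.

\begin{lem}\label{nillem}
\begin{enumerate}
\item The image of $\C C$ generates $\Nil^k\C C$ as a thick subcategory, and $N^k$ takes Karoubi sequences to cofiber sequences.
\item If $\C C$ has a bounded $t$-structure, then $\pi_jN^k(\C C)=0$ for $j\geq-1$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) View an object $M$ of $\Nil^k\C C$ as a module over $A=\Z\langle x_1,\dots,x_k\rangle$, and let $I\subset A$ be the augmentation ideal. The right module $I^r$ is free on the words of length $r$. For large $r$, both maps
$$I^{2r}\otimes_AM\To I^r\otimes_AM\To M$$
are therefore null on underlying objects.

In $\operatorname{Ind}\C C$, every $A$-module $L$ is the cofiber of a map of induced modules $(A\otimes L)^k\to A\otimes L$. It follows that a composite of two module maps which are null on underlying objects is null. Hence $M$ is a retract of $(A/I^{2r})\otimes_AM$. This is a finite extension of the objects $(I^j/I^{j+1})\otimes_AM$, which have zero endomorphisms.

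The mapping spectrum in $\Nil^k\C C$ between two objects $M,M'$ of $\C C$ is
$$\map(M,M')\oplus\map(M,M')^k[-1].$$
Thus $\Nil^k\C C\simeq\C C\otimes_\Z\Nil^k(\Perf\Z)$, and (K2) applies.

(2) Truncation of underlying objects gives a bounded $t$-structure on $\Nil^k\C C$. Its heart consists of the objects $M$ of $\C C^\heartsuit$ with $k$ jointly nilpotent endomorphisms. Such an object has the finite filtration $I^jM$, on whose quotients the endomorphisms vanish. The claim follows from (K1) and (K3).
\end{proof}

\begin{prop}\label{regular}
If $\Perf\C U$ admits a bounded $t$-structure, then the map $K(\Perf\C U)\to Q(\C U)$ is an equivalence.
\end{prop}

\begin{proof}
It suffices to show that the degeneracy $K(\C W^0_{\C U})\to K(\C W^k_{\C U})$ is an equivalence for every $k$. Write $\C P=\Perf\C U$, and let $\C S$ be the idempotent completion of $\C S_{\C U}$. Let $\widehat{\C W}^k\subset\Kr^k\C D_{\C U}$ be the thick subcategory of all unipotent tuples, with no condition on $e$. Notice that $\widehat{\C W}^0=\C W^0_{\C U}$.

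Tensoring with the perfect representations of the quiver with $k+1$ parallel arrows gives a Karoubi sequence $\Kr^k\C P\to\Kr^k\C D_{\C U}\to\Kr^k\C S$. The assignment
$$(f_0,\dots,f_k)\longmapsto(M,\,f_0^{-1}f_1-1,\dots,f_0^{-1}f_k-1)$$
identifies the full subcategory of $\Kr^k\C S$ where $f_0$ is invertible with the category of objects of $\C S$ with $k$ endomorphisms. Under this identification, $\widehat{\C W}^k$ is the preimage of $\Nil^k\C S$. Its image contains the objects of $\C S_{\C U}$ with zero endomorphisms, and these generate by Lemma \ref{nillem}(1). We obtain Karoubi sequences
$$\Kr^k\C P\To\widehat{\C W}^k\To\Nil^k\C S,$$
compatible with the degeneracies from $k=0$.

By additivity, source and target give $\KK(\Kr^k\C P)\simeq\KK(\C P)^2$ for all $k$. Therefore
$$\cof\bigl(\KK(\widehat{\C W}^0)\to\KK(\widehat{\C W}^k)\bigr)\simeq N^k(\C S).$$
Both $\C P$ and $\C D_{\C U}$ have bounded $t$-structures; we need no compatibility between them. Lemma \ref{nillem} and the cofiber sequence $N^k(\C P)\to N^k(\C D_{\C U})\to N^k(\C S)$ show that $\pi_jN^k(\C S)=0$ for $j\geq0$. The degeneracy is split by a face map, so $K(\widehat{\C W}^0)\simeq K(\widehat{\C W}^k)$.

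In particular $K_0(\widehat{\C W}^k)$ is generated by constant tuples. The homomorphisms $e(f_a)-e(f_b)$ thus vanish on it, and $\widehat{\C W}^k=\C W^k_{\C U}$.
\end{proof}

\section{Modules over an aisle}\label{aisle}

Suppose from now on that $\C T$ has a bounded $t$-structure \cite{BBD} with heart $\C H$. We index it homologically, so that $\Sigma\C T_{\geq0}=\C T_{\geq1}$. The homology functors extend to exact functors $\pi_j\colon\C A\to\C H$. Together they form an exact functor
$$\pi_\ast\colon\C A\To\C B$$
to the category $\C B$ of finitely supported $\Z$-graded objects of $\C H$. It commutes with $\Sigma$, which acts on $\C B$ by shifting the grading. Let $\C B_{\geq a}\subset\C B$ consist of the objects concentrated in degrees $\geq a$.

Put $\C U=\C T_{\geq0}$, and let $\fp\C U$ be the category of finitely presented $\C U$-modules. Let $r$ denote restriction of $\C T$-modules to $\C U$. For a $\C U$-module $M$ we define $\sigma M$ by $(\sigma M)(W)=M(\Sigma W)$, so that $r\Sigma^{-1}=\sigma r$.

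\begin{prop}\label{modU}
\begin{enumerate}
\item The category $\fp\C U$ is abelian, and $r\colon\C A\to\fp\C U$ is exact. It induces an equivalence $\Perf\C U\simeq D^b(\fp\C U)$.
\item The functor $\sigma$ is an exact endofunctor of $\fp\C U$, and every object is annihilated by a power of $\sigma$.
\item For $j\geq0$, the functor $\pi_j$ factors through $r$ and an exact functor $\pi_j\colon\fp\C U\to\C H$. These functors satisfy $\pi_j\sigma\cong\pi_{j+1}$.
\item The subcategory $\C A_{\C U}$ is closed under extensions. The functor $r$ identifies it, as an exact category, with the kernel of $\pi_0\colon\fp\C U\to\C H$. Moreover, $\pi_0$ induces an equivalence $\fp\C U/\C A_{\C U}\simeq\C H$.
\end{enumerate}
\end{prop}

\begin{proof}
By adjunction $rH_X=H_{\tau_{\geq0}X}$, so $r$ preserves finite presentation. Let $l\colon\fp\C U\to\C A$ be the right exact extension of the inclusion $\C U\subset\C T$. It is fully faithful, its image consists of the modules with a presentation by objects of $\C U$, and $rl\cong1$. In particular, every morphism of $\fp\C U$ is the restriction of a morphism of $\C A$. Since $r$ preserves objectwise kernels and cokernels, $\fp\C U$ is abelian and $r$ is exact.

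The module $M(\Delta)$ has the projective resolution
$$\cdots\To H_{\Sigma^{-1}Y}\To H_{\Sigma^{-1}Z}\To H_X\To H_Y\To H_Z.$$
Its restriction to $\C U$ is a resolution by representable modules. It is finite, because $\tau_{\geq0}\Sigma^{-n}W=0$ for each $W\in\C T$ and all large $n$. This proves (1). The same vanishing and the formula $\sigma H_X=H_{\tau_{\geq0}\Sigma^{-1}X}$ prove (2).

For $j\geq0$, the right exact functors $\pi_jlr$ and $\pi_j$ agree on representable modules, so they are isomorphic. We define $\pi_j$ on $\fp\C U$ to be $\pi_jl$. It is exact, since every morphism of $\fp\C U$ and its kernel are restrictions from $\C A$. The relation $\pi_j\Sigma^{-1}\cong\pi_{j+1}$ on $\C A$ gives the rest of (3).

For (4), take an exact triangle $\Delta$ with $Y,Z\in\C U$. Then $X\in\C U$ if and only if $\pi_0Y\to\pi_0Z$ is an epimorphism, that is, if and only if $\pi_0M(\Delta)=0$. Hence $\C A_{\C U}=l(\Ker\pi_0)$. This category is closed under extensions, by the horseshoe lemma and the exactness of $\pi_0$.

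An object of $\Ker\pi_0$ has a projective resolution over $\C U$ which begins with $H_X\to H_Y\to H_Z$, and this sequence is still exact in the middle over $\C T$. So the first left derived functor of $l$ vanishes on $\Ker\pi_0$, and $l$ is exact on that category. Finally, the exact functor $\pi_0\colon\fp\C U\to\C H$ has the fully faithful right adjoint $A\mapsto H_A$. It is therefore a Serre quotient functor.
\end{proof}

We compare $\Kt(\C T)$ with $K(\C H)$ by means of an Euler characteristic. Let $g\colon\C D_{\C U}\to\C C$ be an exact functor to a stable $\infty$-category. Sending a tuple $M\to N$ to the pair $(gM,gN)$ induces a map
$$\varepsilon_g\colon Q(\C U)\To\cof\bigl(K(\C C)\xrightarrow{\ \mathrm{diag}\ }K(\C C)\times K(\C C)\bigr)\simeq K(\C C),$$
where the last equivalence is given by the difference. This map is natural in $g$, and it is defined in the same way with $\C T$ in place of $\C U$. Its restriction to $K(\Perf\C U)$ is $K(g)$. Its restriction to $|K(\C V^\bullet_{\C U})|$ factors through $K(\C A_{\C U})$ as
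$$K(g)-K(g\Phi)=K(g)+K(g\Sigma^{-1}).$$
Taking $g=\pi_\ast\colon\C D\to D^b\C B$, we obtain
$$\chi\colon\Kt(\C T)\To G=\cof\bigl(1+\Sigma^{-1}\colon K(\C B)\to K(\C B)\bigr).$$

We have $K_n(\C B)=K_n(\C H)[t,t^{-1}]$, with $\Sigma$ acting as $t$. Multiplication by $1+t^{-1}$ is injective, and evaluation at $t=-1$ identifies its cokernel with $K_n(\C H)$. Thus the inclusion of $\C H$ in degree $0$ induces an equivalence
\begin{equation}\label{HG}
K(\C H)\stackrel{\simeq}\To G.
\end{equation}

\begin{prop}\label{key}
For every $a\in\Z$, the composite $\Kt(\C T_{\geq a})\to\Kt(\C T)\xrightarrow{\chi}G$ is an equivalence.
\end{prop}

\begin{proof}
After reindexing the $t$-structure we may take $a=0$. The functors $\pi_j$ with $j<0$ vanish on $\C D_{\C U}$, and $\pi_0$ vanishes on $\C A_{\C U}$. Write $\sigma$ also for the endofunctor of $\C B_{\geq0}$ which lowers degrees by one and discards degree $-1$. By Proposition \ref{modU} and the naturality of $\varepsilon$, the composite in question is the map on horizontal cofibers in the commutative diagram
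$$\xymatrix@C=48pt@R=18pt{
|K(\C V^\bullet_{\C U})|\ar[r]\ar[d]&Q(\C U)\ar[d]^{\varepsilon_r}\\
K(\C A_{\C U})\ar[r]^{(1+\sigma)i}\ar[d]_{\pi_\ast}&K(\fp\C U)\ar[d]^{\pi_\ast}\\
K(\C B_{\geq1})\ar[r]^{(1+\sigma)i}\ar[d]&K(\C B_{\geq0})\ar[d]\\
K(\C B)\ar[r]^{1+\Sigma^{-1}}&K(\C B).}$$
Here $i$ denotes the inclusions of Serre subcategories. We check that each square induces an equivalence on horizontal cofibers.

In the top square, the left map is an equivalence by Proposition \ref{resol}. By Proposition \ref{modU}(1), the category $\Perf\C U\simeq D^b(\fp\C U)$ has a bounded $t$-structure. Hence $K(\Perf\C U)\to Q(\C U)$ is an equivalence by Proposition \ref{regular}. Its composite with $\varepsilon_r$ is the equivalence induced by $r$. So the right map is an equivalence too.

For the middle square, recall that $\fp\C U$ is the increasing union of the Serre subcategories $\Ker\sigma^n$. Therefore $\sigma$ acts locally nilpotently on $K_\ast(\fp\C U)$, and $1+\sigma$ is a self-equivalence of $K(\fp\C U)$. The same holds for $\C B_{\geq0}$. Since $\pi_\ast$ commutes with $i$ and with $\sigma$, we may replace $(1+\sigma)i$ by $i$ in both rows. By (K1), the map on cofibers is then induced by
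$$\pi_0\colon\fp\C U/\C A_{\C U}\To\C B_{\geq0}/\C B_{\geq1}=\C H.$$
This is an equivalence by Proposition \ref{modU}(4).

In the bottom square, the upper map is given on homotopy groups by
$$1+t^{-1}\colon tK_n(\C H)[t]\To K_n(\C H)[t].$$
It is injective, and evaluation at $t=-1$ identifies its cokernel with $K_n(\C H)$, just as for the lower map.
\end{proof}

We can now deduce the main theorem.

\begin{proof}[Proof of Theorem \ref{two}]
The $t$-structure is bounded, so $\C A$, $\C D$ and $\Perf\C T$ are the increasing unions of their counterparts for $\C U=\C T_{\geq a}$ as $a\to-\infty$. The quotient $\C D/\Perf\C T$ is then the filtered colimit of the $\C S_{\C U}$. Unipotence of a tuple amounts to finitely many equations in this quotient, so it holds at a finite stage. Hence $\C V^k$ and $\C W^k$ are also the unions of their relative versions, and
$$\Kt(\C T)\simeq\operatorname*{colim}_{a\to-\infty}\Kt(\C T_{\geq a}).$$
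By Proposition \ref{key}, $\chi\colon\Kt(\C T)\to G$ is an equivalence.

It remains to compute $\chi\iota$. Let $\Delta$ be the exact triangle of a short exact sequence in $\C H$. Then $\pi_\ast M(\Delta)=0$, so $\pi_\ast$ annihilates every term of the cofiber sequence \eqref{theta}. The functor $s\colon\eff\C H\to\C V^0$ used to define $\iota$ thus becomes the zero functor after applying $\pi_\ast$.

It follows that $\chi\iota$ factors through $K(\C B)\to G$ by means of the map induced by
$$\pi_\ast\colon\Perf\C H/\Ac\C H=D^b\C H\To D^b\C B.$$
This functor is the inclusion in degree $0$. Hence $\chi\iota$ is the equivalence \eqref{HG}, and $\iota$ is an equivalence.
\end{proof}

\end{document}
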